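# The maximum number of cycles in a graph with given cyclomatic number

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Psi(r)$ be the maximum number of cycles in a connected graph with cyclomatic number $r$. Entringer and Slater conjectured in 1981 that $\Psi(r)\sim 2^{r-1}$. The best previous upper bound was $\frac{15}{16}2^r$. We prove the conjecture and, for all large $r$, determine $\Psi(r)$ exactly together with the extremal graphs. We do the same for planar graphs. One step is analogous to the minimal-chord injection of Bucić, Devlin, Hendon, Horne and Lund.

## 1. Introduction

Let $c(G)$ be the number of cycles in a connected graph $G$, and let $r=|E(G)|-|V(G)|+1$ be its cyclomatic number.

**Previous results.** Ahrens [1] proved in 1897 that $\Psi(r)\le 2^r-1$. Entringer and Slater [6] showed that the maximum is attained by a cubic graph, gave examples with more than $2^{r-1}$ cycles, and conjectured that $\Psi(r)\sim2^{r-1}$.

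Aldred and Thomassen [4] obtained the upper bound $\frac{15}{16}2^r$, and the bound $(1+o(1))2^{r-1}$ for planar graphs. To my knowledge neither has been improved. Alahmadi, Aldred, dela Cruz, Solé and Thomassen [2] proved $c(G)\le 2^{r-1}$ for graphs with $p$ vertices and more than $2p+3\log_2(3p)$ edges. According to AlBdaiwi [3], the best lower bound is due to Horak [7] and has an exponential second term, and there was no viable conjecture for the exact value.

**Rings.** We use two kinds of pieces.

- A *rung* is an edge. Both its ends are left terminals, and both are right terminals.
- A *square* is a $K_{2,2}$. One side consists of its left terminals, and the other of its right terminals.

A *ring* is a cubic graph obtained by arranging pieces cyclically and joining the right terminals of each piece to the left terminals of the next by a perfect matching. We also allow at most one exceptional piece, a *neck*. This is an edge $xy$, with $x$ joined to both right terminals of the preceding piece and $y$ to both left terminals of the next.

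Let $R_r$ be the ring with $m=\lfloor (r-1)/2\rfloor$ squares, no neck, and no rung if $r$ is odd or one rung if $r$ is even. It has cyclomatic number $r$, and up to isomorphism it does not depend on the matchings.

**Theorem 1.** *For all sufficiently large $r$, with $m=\lfloor (r-1)/2\rfloor$,*
$$\Psi(r)=2^{r-1}+\begin{cases}(4m+1)2^{m-1}-3m,& r\text{ odd},\\ (4m+9)2^{m-1}-3m-4,& r\text{ even}.\end{cases}$$
*Among planar graphs the maximum is $2^{r-1}+(r-1)(r-2)$. Up to subdividing edges and attaching trees, the unique extremal graphs are $R_r$ and the prism $C_{r-1}\square K_2$, respectively.*

This follows from a structure theorem.

**Theorem 2.** *For all sufficiently large $r$, every simple 3-edge-connected cubic graph with cyclomatic number $r$ and at least $2^{r-1}$ cycles is a ring.*

We also answer Open Problem 2 of [2] for large order.

**Corollary 3.** *For large $p$, every connected 4-regular multigraph on $p$ vertices has at most $2^p+p$ cycles.*

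The new results are the upper bounds and the structure and uniqueness statements. I claim no novelty for the constructions: for odd $r$, $R_r$ is the known crossed prism, and I have not compared it with the construction in [7]. The threshold on $r$ is not computed. Some threshold is necessary, since the Petersen graph has 57 cycles and $R_6$ has 56.

**Method.** Bucić, Devlin, Hendon, Horne and Lund [5] proved that at most half of the permutations on a digraph are derangements. Their key step cuts a Hamilton cycle along its first minimal forward chord. Minimality makes the removed part rigid, and the operation can be decoded.

In Section 3 we apply an analogous operation, a step of loop erasure, to non-backtracking walks. Here minimality makes the removed part a cycle, and decoding bounds self-intersecting walks in terms of cycles. This supplies enough cycles for a second moment argument, which shows that a cubic graph with few disjoint short cycles has only $o(2^r)$ cycles (Section 4). If there are many disjoint short cycles, a single parity condition controls the count (Section 5), and this forces a ring (Section 6).

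## 2. Preliminaries

We write $\log$ for $\log_2$. Cycles are identified with their edge sets, and disjoint cycles are vertex-disjoint. For an edge set $A$, the graph $G-A$ keeps all vertices. The cut of a vertex set $X$ is $\delta(X)$. The number of components of $H$ is $\kappa(H)$, and $\beta(H)=e(H)-v(H)+\kappa(H)$.

Through Section 6, $G=(V,E)$ is a simple connected cubic graph with $n=2r-2$ vertices, where $n$ is large. Its cycle space $Z\le\mathbb F_2^E$ has dimension $r$. The elements of $Z$ are the unions of disjoint cycles.

For $A\subseteq E$, define $x_A\in Z^*$ by $x_A(F)=|A\cap F|\bmod 2$, and put
$$W_A=\{x_{A'}:A'\subseteq A\}.$$
Recall that $x_A=0$ if and only if $A$ is a cut. Restriction to $A$ is a linear map whose kernel is the cycle space of $G-A$. This gives two facts.

**(F1)** If $F$ is uniform in an affine subspace of $Z$, then each possible value of $F\cap A$ has probability at least $2^{-|A|}$.

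**(F2)** If $F$ is uniform in $Z$ and $A\in Z$, then $\Pr(A\subseteq F)=2^{-|A|+\kappa(G-A)-1}$.

The next lemma is a standard argument going back to Erdős and Pósa.

**Lemma 4.** *If $H$ has $v\geq1$ vertices, maximum degree at most 3, and no cycle shorter than $\gamma$, then $\beta(H)\le v(2\log v+3)/\gamma$.*

*Proof.* Repeatedly delete vertices of degree at most 1. This does not change $\beta$. If anything remains, it has a cycle with at most $2\log v+2$ vertices of degree 3. Indeed, either some component is a cycle, or we can suppress the vertices of degree 2 and use breadth-first search in the resulting cubic multigraph.

Deleting the vertices of this cycle removes at least $\gamma$ vertices and lowers $\beta$ by at most $2\log v+3$. Now iterate. ∎

## 3. Cutting along the first minimal chord

**Lemma 5.** *Let $N$ be large and $L=\lfloor(\log N)^{3/2}\rfloor$. Let $H$ be a simple graph on $N$ vertices with maximum degree at most 3, in which at most $N^{0.9}$ vertices have degree less than 3. Then*
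$$w:=\sum_{C\text{ a cycle of }H,\ |C|\le L}2^{-|C|}\ \ge\ \frac{\ln\log N}{100}.$$

*Proof.* We may assume $w\le L$. All walks $v_0\dots v_t$ in this proof are non-backtracking and have length $t\le L$. The *weight* of such a walk is $2^{-t}$. The walks of a given length with a given first vertex, or a given last vertex, have total weight at most $3/2$.

A walk is *closed* if $t>0$ and $v_0=v_t$. It is *tight* if in addition $v_1\ne v_{t-1}$. A *round* is a closed walk that traverses a cycle once. A cycle $C$ gives $2|C|$ rounds, so the rounds have total weight at most $2Lw$.

**Step 1: the injection.** A *forward chord* of a walk is a pair $i<j$ with $v_i=v_j$. Order the chords by inclusion of the intervals $[i,j]$. Cutting a closed walk at its first minimal forward chord writes it as $\alpha\gamma\omega$, where $\gamma=v_i\dots v_j$. By minimality, $\gamma$ is a round.

Let $R(v)$ be the total weight of closed walks starting at $v$. The triple $(\alpha,\gamma,\omega)$ determines the walk, so
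$$\sum_vR(v)\le 2Lw\,(3L/2)^2\le5L^4 .$$
Hence at most $5L^4N^{1/2}$ vertices have $R(v)>N^{-1/2}$. Delete all edges at these vertices to obtain $H'$. At most $2N^{0.9}$ vertices of $H'$ have degree less than 3.

Suppose that $\alpha\gamma\omega$ is a tight walk in $H'$ but not a round. Then the shortcut $\omega\alpha$ is a closed walk at the first vertex of $\gamma$; tightness ensures that it does not backtrack. We can recover the original walk from $\gamma$, the shortcut, and the length of $\alpha$. Weights multiply, so the tight walks in $H'$ that are not rounds have total weight at most
$$2Lw\cdot N^{-1/2}\cdot L=o(1).$$

Let $a_s$ be the total weight of tight walks of length $2s$ in $H'$. A cycle of length $2s$ gives $4s$ rounds, so
$$\sum_{s\le L/2}\frac{a_s}{s}\le4w+o(1).\tag{1}$$

**Step 2: there are many tight walks.** Let $n_t$ count the walks of length $t$ in $H'$. At most $3N^{0.9}2^t$ of them end at a vertex of degree less than 3, and each of the others extends in two ways. Also $n_1\ge3(N-2N^{0.9})$. By induction, for $1\le t\le L$,
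$$\tfrac32N\ \ge\ n_t2^{-t}\ \ge\ \tfrac32N-3tN^{0.9}\ \ge\ N.$$
By Cauchy–Schwarz, at least $n_t^2/N^2\ge4^t$ ordered pairs of walks of length $t$ share both their first and their last vertex. If $t\ge\log(3N)$, at least $4^t/2$ of these pairs consist of distinct walks.

Let $t\le L/2$. From such a pair, remove the longest common initial and final segments. The first remaining walk, followed by the reverse of the second, is a tight walk of some length $2s\le2t$. Each tight walk of length $2s$ arises from at most $(t-s+1)2^{t-s}$ pairs. Therefore
$$\sum_{s\le t}a_s\,(t-s+1)2^{-(t-s)}\ge\frac12\qquad(\log(3N)\le t\le L/2).$$
Divide by $t$ and sum over this range. Using $1/t\le1/s$ and $\sum_{j\ge0}(j+1)2^{-j}=4$, we get
$$4\sum_{s\le L/2}\frac{a_s}s\ge\Big(\frac14-o(1)\Big)\ln\log N.$$
Together with (1), this gives $w\ge(\frac1{64}-o(1))\ln\log N$. ∎

## 4. Graphs with few disjoint short cycles

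Put $g=\lfloor(\log n)/10\rfloor$.

**Proposition 6.** *If every family of disjoint cycles of length at most $g$ in $G$ has fewer than $\sqrt n$ members, then $c(G)=o(2^r)$, uniformly in $G$.*

*Proof.* **Step 1: a well-connected part.** We use a minimality argument in the style of Komlós–Szemerédi expanders. Let $B$ be the vertex set of a maximal family of disjoint cycles of length at most $g$. Put $f(x)=x^{2/3}/2$. Choose a smallest nonempty set $U\subseteq V\setminus B$ with $|\delta(U)|\le f(|U|)$. Such a set exists, since $|B|\le g\sqrt n$ and so $V\setminus B$ qualifies.

Let $N=|U|$ and $L=\lfloor(\log N)^{3/2}\rfloor$. Every cycle in $G[U]$ has length at least $g+1>(\log N)/10$. Also $\beta(G[U])\ge N/4$, because $|\delta(U)|\le N/2$. Lemma 4 gives $g\le4(2\log N+3)$, so $N\to\infty$ with $n$.

Suppose $Y\subset U$ has size $y$, where $0<y\le N/2$, and sends $e$ edges to $U\setminus Y$. Minimality of $U$ gives
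$$f(y)+f(N-y)<f(N)+2e.$$
By concavity, $f(N)-f(N-y)\le yf'(y)=\frac23f(y)$. Hence
$$y<(12e)^{3/2}.\tag{2}$$
In particular, $G[U]$ is connected.

Let $\rho=\lfloor(\log N)/30\rfloor$. Call a vertex of $U$ *deep* if its distance from $V\setminus U$ exceeds $2\rho$. (If $U=V$, every vertex is deep.) At most $N^{2/3}4^\rho\le N^{3/4}$ vertices of $U$ are not deep. Call a cycle *good* if it has length at most $L$ and all its vertices are deep.

**Step 2: deleting good cycles separates very little.** Let $A$ be one good cycle or the union of two disjoint good cycles. Set aside a largest component of $G[U]-A$ and call the others *small*.

*Claim. Every small component is a component of $G-A$. Together they have at most $z$ vertices, for some $z=z(N)=o(\log N)$.*

Each small component $K$ meets $V(A)$, and by (2) it has at most $(24L)^{3/2}\le L^2$ vertices. Suppose $K$ has a neighbour outside $U$. Then $K$ contains a vertex at distance exactly $\rho+1$ from $V\setminus U$. The ball of radius $\rho-1$ about this vertex lies in $U\setminus V(A)$, and hence in $K$. By the girth bound, this ball has at least $2^{\rho-1}>L^2$ vertices. This contradiction proves the first assertion.

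Let the small components have $y$ vertices in total, and let $H$ be their union with the cycles of $A$. There are at most $2L$ small components, so $v(H)\le2L+y\le3L^3$. All degrees in $H$ are at least 2, and $y$ vertices have degree 3. By Lemma 4,
$$y\le2\beta(H)\le(2L+y)\cdot O\!\left(\frac{\log L}{\log N}\right).$$
Thus $y=O(L\log L/\log N)=o(\log N)$, proving the claim.

Let $F$ be uniform in $Z$, and put $p_C=\Pr(C\subseteq F)$. Every component of $G-A$ meets $V(A)\subseteq U$. So $\kappa(G-A)-1$ is at most the number of small components, which is at most $z$. By (F2), good cycles satisfy
$$2^{-|C|}\le p_C\le2^{z-|C|}\le\theta:=N^{-1/11},$$
and disjoint good cycles satisfy
$$\Pr(C\cup D\subseteq F)\le2^zp_Cp_D.\tag{3}$$

Suppose $C$ and $D$ are at distance greater than $z$. Then no small component for $A=C\cup D$ meets both. A small component meeting only $C$ is a component of $G-C$ other than the one containing $D$, and symmetrically. Hence
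$$\kappa(G-A)-1\le(\kappa(G-C)-1)+(\kappa(G-D)-1).$$
By (F2), in this case
$$\Pr(C\cup D\subseteq F)\le p_Cp_D.\tag{4}$$

**Step 3: the second moment.** For a family $\mathcal C$ of good cycles, the *load* of a vertex is the sum of $p_C$ over the members containing it. Choose a maximal family $\mathcal C$ with all loads at most $2\theta$, and put $\mu=\sum_{C\in\mathcal C}p_C$.

We claim that $\mu\ge(\ln\log N)/100$. Otherwise at most $L\mu/\theta\le N^{3/4}$ vertices have load above $\theta$. In $G[U]$, delete all edges at these vertices and at the vertices that are not deep. The resulting graph satisfies the hypothesis of Lemma 5. By maximality, all its cycles of length at most $L$ belong to $\mathcal C$. Lemma 5 then gives $\mu\ge(\ln\log N)/100$, a contradiction.

Let $X$ count the members of $\mathcal C$ contained in $F$, so that $\mathbb EX=\mu$. Distinct intersecting cycles cannot both lie in $F$. At most $3L2^z$ vertices are within distance $z$ of a given good cycle. So (3) and (4) give
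$$\operatorname{Var}X\le\mu+\mu\cdot2^z\cdot3L2^z\cdot2\theta=(1+o(1))\mu.$$
If $F$ is a cycle then $X\le1$. By Chebyshev's inequality, $c(G)/2^r=O(1/\mu)=o(1)$. ∎

## 5. Graphs with many disjoint short cycles

**Lemma 7.** *Let $s,k$ be positive integers, and let $\mathcal D$ be a family of at least $3gsk$ disjoint cycles of length at most $g$. Let $W_0$ be a subspace contained in $W_D$ for every $D\in\mathcal D$. Then at least one of the following holds.*

*(a) For some $s$ members $D$, the sum of the spaces $W_D/W_0$ is direct.*

*(b) Some $\psi\notin W_0$ belongs to $W_D$ for at least $k$ members $D$.*

*Proof.* Suppose (a) fails. Take a maximal subfamily whose quotient spaces have a direct sum, and let $A$ be the union of its cycles. Then $|V(A)|<gs$. At least $2gsk$ members $D$ remain, and by maximality each has $W_D\cap W_A\not\subseteq W_0$.

For $X\subseteq V$, put $\varphi(X)=x_{\delta(X)\cap A}$. This function is additive on disjoint sets, depends only on $X\cap V(A)$, and vanishes on every component of $G-A$. Fix a root in each component of $G-A$.

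Let $D$ be a remaining member, and let $J$ be the component of $G-A$ containing it. Choose $A'\subseteq A$ and $A''\subseteq D$ with $x_{A'}=x_{A''}\notin W_0$. Then $A'\cup A''$ is a cut $\delta(X)$. The set $X$ is a union of components of $G-A-D$, and $\varphi(X)\notin W_0$. So some component of $J-D$ has $\varphi$-value outside $W_0$.

The values on the components of $J-D$ sum to zero, so at least two of them lie outside $W_0$. Choose such a component $K_D$ that does not contain the root. Since $\delta(K_D)\subseteq A\cup D$,
$$\varphi(K_D)=x_{\delta(K_D)\cap D}\in W_D\setminus W_0.$$

We show that any two sets $K_D,K_{D'}$ are nested or disjoint. We may assume that $D$ and $D'$ lie in the same $J$. If $D'$ does not lie in $K_D$, then $K_D$ is connected in $J-D'$. It is therefore contained in $K_{D'}$ or disjoint from it. The same holds with the roles exchanged.

In the remaining case, $D'$ lies in $K_D$ and $D$ lies in $K_{D'}$. The component of $J-D$ containing the root meets $D$ and avoids $D'$. So the root is joined to $D$ in $J-D'$. This puts the root in $K_{D'}$, a contradiction.

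The nonempty sets $K_D\cap V(A)$ thus form a laminar family, so they take fewer than $2gs$ distinct values. At least $k$ of them coincide, which gives (b). ∎

The next lemma is related to Zaslavsky's description of balancing vertices in signed and gain graphs.

**Lemma 8.** *For disjoint cycles $D_1,D_2,D_3$, we have $\dim(W_{D_1}\cap W_{D_2}\cap W_{D_3})\le1$.*

*Proof.* The space $W_{D_i}$ is the annihilator of $Z_i=\{F\in Z:F\cap D_i=\emptyset\}$. So we must show that $Z'=Z_1+Z_2+Z_3$ has codimension at most 1.

Contract the edges of each $D_i$ to a vertex $v_i$, keeping all other edges. Restriction maps $Z$ onto the cycle space of the contracted multigraph. Its kernel is $\langle D_1,D_2,D_3\rangle\subseteq Z'$. Let $Y$ be the image of $Z'$. An element of the contracted cycle space that avoids $v_i$ has a lift in $Z_i$, and so belongs to $Y$.

Let $Q,Q'$ be cycles through all of $v_1,v_2,v_3$. Each splits into three paths, one for each pair of these vertices. Pairing the corresponding paths writes $Q+Q'$ as a sum of three elements of the cycle space, each avoiding some $v_i$. Thus $Q+Q'\in Y$. Cycles span the cycle space, so $Y$ has codimension at most 1. ∎

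Put $h=n^{1/10}/2$.

**Proposition 9.** *If $c(G)\ge2^{r-1}$, then there is a nonzero $\chi\in Z^*$ with the following properties.*

*(i) Some cycle $D$ of length at most $g$ has $\chi\in W_D$ and $\chi(D)=0$.*

*(ii) Every cycle of length at most $h$ meets every cycle $Q$ with $\chi(Q)=1$.*

*Proof.* Let $s=\lceil n^{1/5}\rceil$. By Proposition 6, there are at least $\sqrt n\ge27g^2s^2$ disjoint cycles of length at most $g$. Apply Lemma 7 with $W_0=0$ and $k=9gs$. If (b) holds, with common functional $\chi$, apply it again to those $9gs$ cycles with $W_0=\langle\chi\rangle$ and $k=3$. This time Lemma 8 excludes (b).

We obtain disjoint cycles $D_1,\dots,D_s$ of length at most $g$, and a space $W_0\subseteq\bigcap_i W_{D_i}$ of dimension at most 1, such that the spaces $W_{D_i}/W_0$ have a direct sum.

Let $Z_0\le Z$ be the annihilator of $W_0$. Each $D_i$ belongs to $Z_0$, since $W_0\subseteq W_{D_j}$ for $j\ne i$. For uniform $F\in Z_0$, directness of the sum makes the sets $F\cap D_i$ independent. By (F1), each event $D_i\subseteq F$ has probability at least $2^{-g}\ge n^{-1/10}$. If $F$ is a cycle, at most one of these events occurs. So the fraction of elements of $Z_0$ that are cycles is at most
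$$\eta:=s(1-n^{-1/10})^{s-1}<2^{-h}.$$
Since $c(G)\ge2^{r-1}$, we have $Z_0\ne Z$. Thus $W_0=\langle\chi\rangle$ with $\chi\neq0$, and (i) holds.

Every cycle on which $\chi=1$ meets all the $D_i$, so it has length at least $s>h$. Suppose a cycle $C$ of length at most $h$ is disjoint from such a cycle $Q$. Then $\chi(C)=0$ and $\chi(C\cup Q)=1$. By (F1), at least a $2^{-h}$ fraction of the coset $\{\chi=1\}$ contains $C$. None of these elements is a cycle. Hence
$$c(G)\le2^{r-1}(1-2^{-h}+\eta)<2^{r-1},$$
a contradiction. ∎

## 6. Proof of Theorem 2

Now let $G$ also be 3-edge-connected, with $c(G)\ge2^{r-1}$. Take $\chi$ and $D$ from Proposition 9. Call $F\in Z$ *winding* if $\chi(F)=1$. By (ii) and Lemma 4, for large $n$,
$$\beta(H)\le v(H)/100\quad\text{for every subgraph $H$ disjoint from some winding cycle.}\tag{5}$$
At most $2|Q|$ edges meet the vertices of a cycle $Q$, so $\beta(G-V(Q))\ge n/2-|Q|$. By (5), every winding cycle therefore has length at least $0.49n$.

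A *signature* is an edge set $A$ with $x_A=\chi$. Signatures are nonempty, and any two differ by a cut. Adding a cut to a signature gives a signature. A *gate* is a signature with at most two edges. By 3-edge-connectivity, distinct gates are disjoint, and at most one gate has size 1.

**Step 1: there are at least two gates.** Choose a signature $A\subseteq D$. Its size is even, since $\chi(D)=0$. Hence $V(D)$ has a partition into nonempty sets $S,T$ such that $A$ is the set of edges of $D$ between them.

Every $S$–$T$ edge cut in $G-D$ is a signature, because its union with $A$ is a cut of $G$. Every $S$–$T$ path in $G-D$, together with an arc of $D$, forms a winding cycle.

Suppose there is at most one gate. If there is one, give one of its edges capacity 3. Give all other edges capacity 1. Every $S$–$T$ cut in $G-D$ now has capacity at least 3. By the max-flow min-cut theorem, there are three $S$–$T$ paths that together respect the capacities.

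Since $G$ is cubic, only the ends of the special edge can be interior to more than one of these paths. So one path has at most $n/3+2$ interior vertices. It gives a winding cycle of length at most $n/3+2+g<0.49n$, a contradiction.

**Step 2: a maximal cyclic decomposition.** Consider partitions of $V$ into nonempty parts $P_1,\dots,P_k$, indexed cyclically with $k\ge2$, together with distinct gates $A_1,\dots,A_k$. We require that each edge of $A_i$ joins $P_i$ to $P_{i+1}$, and that every other edge lies inside a part. The union of two distinct gates is a cut, so Step 1 provides such a decomposition. Choose one with $k$ as large as possible.

Fix $P=P_i$ and put $p=|P|$. Let $S$ and $T$ now denote the sets of ends in $P$ of $A_{i-1}$ and $A_i$, respectively. Since $|\delta(P)|\le4$, 3-edge-connectivity implies that both $G[P]$ and $G-P$ are connected.

An $S$–$T$ edge cut in $G[P]$ differs from $A_{i-1}$ by a cut of $G$. If it had at most two edges, it would be a new gate and would refine the decomposition. So every such cut has at least three edges.

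Let $R$ be a shortest $S$–$T$ path in $G[P]$, and let it have $\ell$ vertices. Since $G-P$ is connected, $R$ extends to a cycle that uses exactly one edge of $A_i$ and meets $P$ only in $R$. This cycle is winding.

The graph $G[P]$ has at least $(3p-4)/2$ edges, and at most $2\ell-1$ of them meet $R$. Hence $\beta(G[P]-V(R))\ge p/2-\ell$. (This is trivial if $R$ spans $P$.) By (5),
$$\ell\ge0.49p.\tag{6}$$

**Step 3: identifying the parts.** Suppose $S\cap T\ne\emptyset$. Then $\ell=1$, so $p\le2$. If $p=1$, the two gates at $P$ have sizes 1 and 2. If $p=2$, then $G[P]$ is an edge, and each of its ends meets one edge of each gate. Thus $P$ is a rung.

Suppose instead that $S\cap T=\emptyset$. By Menger's theorem, $G[P]$ has three edge-disjoint $S$–$T$ paths with no interior vertex in $S\cup T$. They are internally disjoint because $G$ is cubic. Vertices of $S\cup T$ have degree at most 2 in $G[P]$, so $|S|=|T|=2$. It follows that $p\ge4+3(\ell-2)$.

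With (6), this gives $0.49p\le(p+2)/3$, so $p=4$. Now $G[P]$ is a 4-cycle with at least three edges between $S$ and $T$. Thus $P$ is a square.

Finally, single-vertex parts occur exactly at the two ends of a gate of size 1. There is at most one such gate, and it forms a neck. So $G$ is a ring. ∎

## 7. Counting cycles in rings

**Lemma 10.** *For large $r$, the unique ring with cyclomatic number $r$ and the most cycles is $R_r$. Among planar rings it is the prism. Their numbers of cycles are as stated in Theorem 1.*

*Proof.* In a ring, the gates are the pairs of edges joining consecutive pieces, and the neck edge if present. An element of the cycle space meets all gates with the same parity. Call it winding if this parity is odd.

A winding element uses one edge of each gate and crosses each piece in a single path. So all $2^{r-1}$ winding elements are cycles. Let $b$ be the number of other cycles, and let the ring have $m$ squares and $t$ rungs.

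*Rings without a neck.* Here $r=2m+t+1$. An *interval* is a sequence of consecutive pieces, specified by its first piece and its length, which is at most $m+t$. A non-winding cycle uses zero or two edges of each gate. There are three types.

- Cycles using no gate are the $m$ squares.
- Cycles using some but not all gates run along an interval of at least two pieces. Each square of the interval offers two choices, whether at an end or in the interior, and each rung offers one. An interval with $i$ squares thus carries $2^i$ cycles.
- There are $2^m$ elements using both edges of every gate. If $m\ge1$, exactly half are cycles, since switching the matching in one square exchanges one component with two.

For $t=0$, this gives
$$b=m+m\sum_{i=2}^m2^i+2^{m-1}=(4m+1)2^{m-1}-3m.$$
For $t=1$, it gives
$$b=m+\sum_{i=2}^m(m-i+1)2^i+\sum_{i=1}^m(i+1)2^i+2^{m-1}=(4m+9)2^{m-1}-3m-4.$$
So $R_r$ has $b=(2m_0+O(1))2^{m_0}$, where $m_0=\lfloor(r-1)/2\rfloor$.

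In general, intervals ending in a square contribute at most $(m+t)2^{m+1}$. Those starting in a square and ending in a rung contribute at most $t2^{m+1}$. The remaining intervals contribute at most $t^22^m$. Counting single squares as intervals, we obtain
$$b\le\big(2m+(t+2)^2\big)2^m.$$
Any neckless ring other than $R_r$ has $m=m_0-j$ and $t\le2j+1$ for some $j\ge1$. It therefore has $b\le(m_0+O(1))2^{m_0}$, uniformly in $j$.

*Rings with a neck $xy$.* Here $r=2m+t+2$, so $m\le m_0-t/2$. Non-winding cycles avoid the edge $xy$. They are counted as above by intervals of the linear sequence running from $y$ to $x$, where $x$ and $y$ each offer one choice. At most $(t+3)^2$ intervals omit exactly $i$ squares on the left and $i'$ on the right. Thus
$$b\le(t+3)^2\sum_{i,i'\ge0}2^{m-i-i'}=4(t+3)^22^m=O(2^{m_0}).$$
Hence $R_r$ is the unique best ring.

*Planar rings.* A large ring with a square has a $K_{3,3}$ minor: keep the square, contract the preceding piece to one vertex, and contract all other pieces to another. A ring consisting only of rungs is a prism or a non-planar Möbius ladder. The prism has $b=(r-1)(r-2)$. The ring with a neck and no squares has $b=\binom r2$, which is smaller. ∎

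## 8. Reduction to cubic graphs

In this section we allow multigraphs, and count loops and pairs of parallel edges as cycles.

Contracting a non-loop edge $e$ preserves $r$ and induces a bijection of cycle spaces. Every cycle of $G/e$ comes from a cycle of $G$. A cycle of $G$ remains a cycle unless $e$ is a chord of it. Hence
$$c(G/e)=c(G)-\#\{\text{cycles having $e$ as a chord}\}.\tag{7}$$

The next lemma strengthens the cubic reduction of [6], using a form of Fleischner's splitting argument.

**Lemma 11.** *Let $G$ be a connected multigraph with $r\ge3$ and $c(G)>2^{r-1}$. There are a contraction $G_1$ of $G$, a simple 3-edge-connected cubic graph $G_2$, and a forest $M\subseteq E(G_2)$, such that $G_1=G_2/M$ and*
$$c(G)=c(G_1)\le c(G_2).$$
*All three graphs have cyclomatic number $r$. If $G$ is planar, $G_2$ can be chosen planar.*

*Proof.* An edge in a cut of size at most 2 is never a chord. Contract such edges until the graph is 3-edge-connected, and call the result $G_1$. By (7), $c(G_1)=c(G)$.

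Let $H$ be any 3-edge-connected multigraph with cyclomatic number $r$ and more than $2^{r-1}$ cycles. It has no loop or cut vertex. Otherwise, for some $1\le a<r$, we would have
$$c(H)\le(2^a-1)+(2^{r-a}-1)\le2^{r-1}.$$

Suppose a vertex $v$ of $H$ has degree at least 4. To *split* two edges $e,f$ at $v$, move their ends from $v$ to a new vertex $u$ and add the edge $uv$. By (7), this does not decrease the number of cycles.

Suppose the split creates a nonempty cut of size at most 2. This cut contains $uv$. Write its side containing $u$ as $X\cup\{u\}$. Then $|\delta_H(X)\triangle\{e,f\}|\le1$, so $\delta_H(X)=\{e,f,e'\}$ for some edge $e'$. As $\deg v\ge4$, the set $X$ is a proper nonempty subset of $V(H-v)$. Since $H-v$ is connected, $e'$ is a bridge of $H-v$ with side $X$, and $e,f$ are the only edges from $v$ to $X$.

Take four edges $e_1,\dots,e_4$ at $v$. Suppose the splits of $\{e_1,e_2\}$ and $\{e_1,e_3\}$ both fail, with corresponding sets $X$ and $Y$. The other ends of the four edges lie in $X\cap Y$, in $X\setminus Y$, in $Y\setminus X$, and outside $X\cup Y$. Deleting at most two edges from the connected graph $H-v$ then leaves at least four components, which is impossible.

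So one of the two splits preserves 3-edge-connectivity. If $H$ is plane, choose $e_2,e_1,e_3$ consecutively around $v$, so that both splits preserve planarity.

Starting from $G_1$, repeat this operation. A multigraph of minimum degree at least 3 has at most $2r-2$ vertices, so the process ends at a cubic graph $G_2$. It is simple, since it is 3-edge-connected and has at least four vertices. ∎

**Proof of Theorem 1.** Lemma 10 gives the lower bounds, and both exceed $2^{r-1}$. Let $G$ be extremal, either among all graphs or among planar graphs. Repeatedly delete leaves and suppress vertices of degree 2. This preserves $c(G)$ and $r$, so we may assume that $G$ is a multigraph of minimum degree at least 3. In particular, $v(G)\le2r-2$.

Apply Lemma 11. By Theorem 2, $G_2$ is a ring. Lemma 10 gives the stated upper bounds, and shows that $G_2$ is $R_r$ or the prism, respectively.

By Menger's theorem, every edge of a 3-edge-connected cubic graph is a chord of some cycle. Since $c(G_1)=c(G_2)$, equation (7) forces $M=\emptyset$. So $G_1=G_2$ has $2r-2$ vertices, and therefore $G=G_1$. ∎

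**Proof of Corollary 3.** Here $r=p+1$. Suppose $c(G)>2^p$, and apply Lemma 11. By Theorem 2, $G_2$ is a ring.

Every edge $e$ of a ring, other than a rung or the neck edge, is a chord of a winding cycle. For an edge of a square, use the other three edges of that square. For an edge of a two-edge gate, use the other edge of the gate and cross both adjacent pieces by spanning paths.

Whether $e$ is a chord of a cycle depends only on $e$ and its four adjacent edges. By (F1), such an edge $e$ is a chord of at least $1/32$ of the winding cycles. By (7) and Lemma 10,
$$c(G_2/e)\le\tfrac{31}{32}2^{r-1}+O(r2^{r/2})<2^{r-1}.$$
So $M$ consists of rungs and possibly the neck edge. In particular, $G_1$ has maximum degree at most 4.

Any contraction in $G$ would create a vertex of degree at least 6, so $G=G_1$. Since $G$ is 4-regular, $M$ is a perfect matching and $G_2$ has no squares. Thus $G$ is the $p$-cycle with every edge doubled, which has exactly $2^p+p$ cycles. ∎
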